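\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linktocpage=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{fact}[equation]{Fact}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cw}{\mathrm{cw}}
\newcommand{\clo}{\mathrm{clo}}
\newcommand{\Db}{\mathrm{Db}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\QFT}{\mathrm{QFT}^n_G(X)}
\newcommand{\Act}{\mathrm{Act}^n_G(X)}
\newcommand{\IO}{(I\Omega^G)^{n+1}(X)}
\newcommand{\hIO}{(\widehat{I\Omega^G_{\mathrm{dR}}})^{n+1}(X)}
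\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Anomaly polynomials and invertible QFT's]{Anomaly polynomials and the classification of non-extended invertible QFT's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-extended version of the Freed--Hopkins conjecture. For every symmetry type $G$ and target manifold $X$, the deformation classes of smooth reflection positive invertible $n$-dimensional quantum field theories, topological or not, form the Anderson dual $\IO$ to $G$-bordism. Yamashita and Yonekura obtained this group by postulating that partition functions have anomaly polynomials, and by allowing only certain deformations. We derive the postulate from the gluing law and reflection positivity, and we allow all deformations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we classify up to deformation the reflection positive invertible quantum field theories (QFT's), without assuming that they are topological or extended. The answer is given by the Anderson dual $(I\Omega^G)^*$ to the tangential $G$-bordism theory, which fits into the exact sequence
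\[
0\to \mathrm{Ext}(\Omega^G_n(X),\Z)\to \IO\to \Hom(\Omega^G_{n+1}(X),\Z)\to 0.
\]
Freed and Hopkins predicted this answer for fully extended theories \cite[Conjecture 8.37]{FH}. Yamashita and Yonekura proposed the following version \cite[Section 1 and Subsection 7.2]{YY}.

\begin{conj}\label{conj}
The deformation classes of non-extended reflection positive invertible $n$-dimensional QFT's with symmetry type $G$ and target $X$ are in bijection with $\IO$.
\end{conj}

The main theorem of \cite{YY} is a model for the group in question. Its authors define a group $\hIO$ of pairs $(\omega,h)$. Here $\omega$ is a closed form on $X$ with coefficients in invariant polynomials, called the \emph{anomaly polynomial}, and $h$ is an $\R/\Z$-valued function of closed $n$-manifolds with background fields. They are required to satisfy
\begin{equation}\label{eq_compat}
h(M_+)-h(M_-)=\int_W\cw(\omega)\pmod \Z
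\end{equation}
for every bordism $W\colon M_-\to M_+$, where $\cw$ is the Chern--Weil construction. A form $\alpha$ of degree $n$ gives a pair $a(\alpha)=(d\alpha,\cw(\alpha))$, and the theorem says that the quotient by these pairs is $\IO$.

When $\exp(2\pi ih)$ is read as a partition function, two things have been put in by hand. The first is \eqref{eq_compat}, a condition about $(n+1)$-manifolds, on which the theory is not defined. It is stated as a physical hypothesis in \cite[Subsection 1.2]{YY}, and \cite[Subsection 7.2]{YY} records that no general proof was known. The second is that the forms $\alpha$ account for all deformations. We show that the theorem remains true when both assumptions are removed.

\subsection{A sketch of the main results}

A \emph{field} on an $n$-manifold consists of a $G_n$-structure, a connection and a map to $X$. An \emph{invertible QFT} is a smooth symmetric monoidal functor from the bordism category of manifolds with fields to super lines. It is \emph{reflection positive} if its partition function is conjugated by reversal of the structure and is positive on doubles. Let $\QFT$ be the group of isomorphism classes of such theories. A \emph{deformation} is any smooth one-parameter family of them.

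Let $\Act$ be the real vector space of \emph{actions}. These are the smooth $\C$-valued functions $S$ of closed manifolds with fields which obey the additive gluing law and $S(\overline M)=\overline{S(M)}$. The precise definitions are in Section \ref{sec_QFT}.

\begin{thm}\label{thm_main}
Let $G$ be a symmetry type, $X$ a manifold and $n\ge1$.
\begin{enumerate}
\item The partition functions of the theories in $\QFT$ are exactly the functions
\[
Z=\exp(S+2\pi ih),\qquad S\in\Act,\quad (\omega,h)\in\hIO.
\]
Two choices of $(S,(\omega,h))$ give the same $Z$ if and only if they differ by $(-2\pi i\,\cw(\alpha),a(\alpha))$ for some form $\alpha$.
\item Sending $Z$ to the class of $(\omega,h)$ gives an exact sequence, natural in $X$,
\[
0\to\Hom(\Omega^G_n(X),\Z)\xrightarrow{2\pi i}\Act\xrightarrow{\exp}\QFT\to\IO\to0.
\]
\item Two theories are deformation equivalent if and only if they have the same image in $\IO$. Thus Conjecture \ref{conj} holds.
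\end{enumerate}
\end{thm}

The same holds if all connections are required to lift the Levi-Civita connection. The classification is also unchanged if partition functions are required to extend holomorphically to the complex metrics of Kontsevich and Segal \cite{KS}, a setting suggested in \cite{YY}. See Subsection \ref{subsec_variants}.

The main step is Theorem \ref{thm_anomaly}, which constructs an anomaly polynomial for \emph{every} invertible QFT, reflection positive or not. It gives \eqref{eq_compat} for cylinders, after an action has been subtracted. Reflection positivity is then used to pass from cylinders to all bordisms.

\subsection{Physical significance}

Theorem \ref{thm_main} says that, up to an action which can be switched off continuously, a unitary invertible theory is of Chern--Simons or Wess--Zumino--Witten type. In particular, the integrality of its anomaly polynomial on all closed $(n+1)$-manifolds follows from axioms which mention only $n$-manifolds.

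The proof follows the renormalization group. We expand the variation of $\log Z$ as the metric is scaled up, and keep the finite part. This infrared limit has a local variation, and the anomaly polynomial is obtained from it by descent.

\subsection{Mathematical significance}

Topological theories were classified by Freed and Hopkins \cite{FH} in the extended case and by Yonekura \cite{Yo} in the non-extended case. Our handle argument in Subsection \ref{subsec_handles} adapts the latter. That invertible topological theories correspond to cut-and-paste invariants is due to Kreck, Stolz and Teichner; see \cite{Sz,HSV}. Proposition \ref{prop_partition} is a smooth version of their result. The model of \cite{YY} was extended to other spectra in \cite{Ya}, with \eqref{eq_compat} still part of the definition.

For non-topological theories, Grady \cite{Gr} proved the fully extended conjecture in the framework of Grady and Pavlov. There the space of deformations is defined as a mapping space between the homotopy types of the smooth source and target. That result does not cover Conjecture \ref{conj}: a non-extended theory can be cut only along closed hypersurfaces, and it is not given with any values in higher codimension.

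For variational problems which are already given by differential operators, it is classical that Chern--Simons terms are the obstruction to finding an invariant Lagrangian. See Anderson \cite{An} for metrics, and \cite{BBH,FP} for related results with gauge fields. Our descent argument belongs to this tradition and uses a lemma of Wald \cite{Wa}. The gluing law does not put us in that situation, however. The variation of $\log Z$ can be a singular distribution (Example \ref{ex_singular}), and the characterization of local functionals in \cite{BDLR} assumes that it is smooth. The infrared limit is what allows us to make no such assumption.

We treat the symmetry types of \cite{FH} with arbitrary targets. We do not treat string structures or higher-form gauge fields, for which \cite{YY} expect a similar statement.

\subsection{The structure of the paper}

Section \ref{sec_prelim} recalls symmetry types and the results of \cite{YY}. Section \ref{sec_QFT} defines invertible QFT's and reduces their study to partition functions. Section \ref{sec_anomaly} constructs the anomaly polynomial. Section \ref{sec_class} proves Theorem \ref{thm_main} and its variants, and gives examples.

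\subsection{Notations and Conventions}

\begin{itemize}
\item The spacetime dimension $n\ge1$ and the target $X$, a manifold without boundary, are fixed.
\item For a graded vector space $N$, $\Omega^k(X;N)$ denotes the forms of total degree $k$, and $\Omega^k_\clo(X;N)$ the closed ones.
\item A family is always a smooth family over a finite-dimensional manifold.
\end{itemize}

\section{Preliminaries}\label{sec_prelim}

\subsection{Symmetry types}

A \emph{symmetry type} $G$ is a sequence of compact Lie groups $G_d\subset G_{d+1}$ with compatible homomorphisms $\rho_d\colon G_d\to \mathrm O(d)$, such that $\mathrm{SO}(d)\subset\rho_d(G_d)$ and $G_d$ is the stabilizer in $G_{d+1}$ of the first basis vector. See \cite[Section 2]{FH} and \cite[Subsubsection 4.1.2]{YY}.

Let $\mathfrak k$ be the Lie algebra of $\ker\rho_d$. For $d\geq3$ it has a unique complementary ideal in $\mathfrak g_d$. Restricting to smaller $d$, we get compatible $G_d$-invariant splittings $\mathfrak g_d=\so(d)\oplus\mathfrak k$ for all $d$. The image $k_0$ of $-1\in\mathrm{Spin}(d)$, $d\ge3$, lies in $\ker\rho_d$, is central in every $G_d$, and satisfies $k_0^2=1$.

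Put
\[
N_d^\bullet=(\mathrm{Sym}^{\bullet/2}\mathfrak g_d^*\otimes\det\rho_d)^{G_d},\qquad N_G^\bullet=\varprojlim_d N_d^\bullet .
\]
The space $N_d^\bullet$ is the real cohomology of $BG_d$ twisted by $\det\rho_d$, and it vanishes in odd degrees \cite[Section 4]{YY}. For even $d$ it contains the Euler class, represented by the Pfaffian $\Pf$.

\begin{lem}\label{lem_poly}
For $k\le n+1$, the restriction $N_G^k\to N_n^k$ is an isomorphism, unless $k=n$ is even. In that case $N_n^n=N_G^n\oplus\R\,\Pf$.
\end{lem}

\begin{proof}
Assume that $k$ is even. For $d\ge1$ the map $BG_d\to BG_{d+1}$ is the universal $S^d$-bundle, with Gysin sequence
\[
H^{k-d-1}(BG_{d+1};\R)\to N^k_{d+1}\to N^k_d\to H^{k-d}(BG_{d+1};\R).
\]
For $d>k$ the middle map is an isomorphism. For $d=k$ it is injective, and the last map sends the Euler class to $\chi(S^k)\ne0$. Hence $N_k^k=N_G^k\oplus\R\,\Pf$. For $d=k-1$ the middle map is surjective with kernel $\R\,\Pf$.
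\end{proof}

\subsection{The differential model}

A \emph{cycle} is a closed manifold $M$ with a principal $G_d$-bundle with connection, an isomorphism $\psi$ from the associated vector bundle to $\R^{d-\dim M}\oplus TM$, and a smooth map $f\colon M\to X$, all taken up to increasing $d$. Bordisms between cycles carry the same data, in product form near the boundary. For $\omega\in\Omega^k(X;N_G)$, evaluating the coefficients of $f^*\omega$ on the curvature gives a form $\cw(\omega)$ with values in the orientation line. If $k=\dim M$, we also write $\cw(\omega)$ for the function $M\mapsto\int_M\cw(\omega)$.

The group $\hIO$ consists of the pairs $(\omega,h)$, where $\omega\in\Omega^{n+1}_\clo(X;N_G)$ and $h$ is an additive $\R/\Z$-valued function of $n$-dimensional cycles satisfying \eqref{eq_compat}. In \cite{YY}, $h$ is also required to be invariant under isomorphisms and homotopies of $\psi$, and to change sign when $\psi$ is composed with a reflection of the trivial summand. These conditions follow from \eqref{eq_compat}, applied to cylinders whose connection and map are pulled back from $M$.

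\begin{fact}[{\cite[Sections 3 and 4]{YY}}]\label{fact_YY}
\begin{enumerate}
\item The map $\cw$ induces an isomorphism $H^k(X;N_G)\simeq\Hom(\Omega_k^G(X),\R)$.
\item The $n$-dimensional cycles and the bordism classes of bordisms between them form a groupoid.
\item The cokernel of the map $a\colon\Omega^n(X;N_G)\to\hIO$ given by $a(\alpha)=(d\alpha,\cw(\alpha))$ is naturally isomorphic to $\IO$.
\end{enumerate}
\end{fact}

\section{Invertible QFT's and their partition functions}\label{sec_QFT}

\subsection{Fields and doubles}

\begin{defn}
A \emph{field} on an $n$-manifold $M$ is a quadruple $\phi=(P,A,e,f)$. Here $P$ is a principal $G_n$-bundle with connection $A$, the coframe $e\colon TM\to V:=P\times_{\rho_n}\R^n$ is an isomorphism, and $f\colon M\to X$ is smooth.
\end{defn}

We often denote a manifold with a field just by $M$. If it is closed, it is a cycle with $\psi=e^{-1}$. Conversely, every $n$-dimensional cycle is joined by a cylinder to one given by a field. Indeed, after a homotopy of $\psi$ the trivial summand is orthonormally framed, and this reduces the structure group to $G_n$. The same reduction applies to homotopies.

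Let $P(1)=P\times_{G_n}G_{n+1}$. Its associated vector bundle is $\R\oplus V$, and $P$ consists of the frames whose first vector is $1\in\R$. The frames whose first vector is $-1$ form a $G_n$-bundle $\overline P$, which inherits a connection and a coframe. This defines the \emph{conjugate} $\overline M$, as in \cite{FH,Yo}. As a cycle, it is obtained by reflecting the trivial summand.

A field on $(-\epsilon,\epsilon)\times Y$ is a \emph{product} if $(P,A,f)$ is pulled back from $Y$ and $e=\nu\,dt+e_Y$, where $\nu$ is a parallel unit section of $V$ and $e_Y\colon TY\simeq\nu^\perp$. Let $J$ be the parallel section of $\so(\R\oplus V)\subset\mathrm{ad}\,P(1)$ which generates the rotation from $1$ towards $\nu$. The gauge transformation $\gamma=\exp(\pi J)$ takes $P$ to $\overline P$. Together with $t\mapsto-t$, it identifies the product field with its conjugate.

Suppose that $M$ is compact and that its field is a product near $Y=\partial M$, with $t$ increasing outwards. Its \emph{double} is $\Db(M)=M\cup_\gamma\overline M$.

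\begin{lem}\label{lem_double}
\begin{enumerate}
\item $\overline{\Db(M)}\simeq\Db(M)$.
\item There is a bordism $W\colon\varnothing\to\Db(M)$, diffeomorphic to $[-1,1]\times M$ with corners rounded, such that $\int_W\cw(\omega)=0$ for all $\omega\in\Omega^{n+1}_\clo(X;N_G)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The conjugate is $M\cup_{\gamma^{-1}}\overline M$. We have $\gamma^2=k_0$, and $k_0$ acts as an automorphism of the field on $M$.

(2) Pull back $P(1)$, its connection and $f$ to $[-1,1]\times M$. Then $\cw(\omega)$ vanishes, being pulled back from an $n$-manifold. The outward normal is $1$ on the top face and $-1$ on the bottom face. On the neck between them it is $\exp(\theta J)1$, where $\theta$ runs from $0$ to $\pi$. The gauge transformation $\exp(\theta J)$ on the neck identifies the boundary with $\Db(M)$, up to a homotopy of $\psi$ and a change of the connection by $\pm J\,d\theta$. We attach a cylinder, with coordinate $\tau$, which makes this change linearly.

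Away from the neck, $\cw(\omega)$ vanishes on the cylinder as before. Over the neck the curvature is $F\pm J\,d\tau\wedge d\theta$, where $F$ is pulled back from $Y$ and annihilates $1$ and $\nu$. In $G_{n+2}$, the rotation by $\pi$ in the plane of $1$ and the new basis vector has determinant one, fixes $F$, and sends $J$ to $-J$. So for every $Q\in N_G$ the term of $Q(F\pm J\,d\tau\wedge d\theta)$ linear in $J$ vanishes. Therefore $\cw(\omega)$ is pulled back from $Y$, and it is zero.
\end{proof}

\subsection{The axioms}

We use the usual geometric bordism category with germs along the boundary; compare \cite{ST,KS}. An object is a closed $(n-1)$-manifold $Y$ with the germ of a field along $\{0\}\times Y\subset\R\times Y$. A bordism $Y_0\to Y_1$ is a compact $n$-manifold with a field defined slightly beyond its boundary, together with identifications of the incoming and outgoing germs with $Y_0$ and $Y_1$. A morphism is an isomorphism class of disjoint unions of a bordism and an isomorphism of germs. Composition is gluing, and the monoidal product is disjoint union. Families of objects and morphisms are fiber bundles with fiberwise fields.

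\begin{defn}
An \emph{invertible QFT} is a symmetric monoidal functor $\mathcal T$ from this category to the groupoid of complex super lines, together with the structure of a smooth line bundle on $\{\mathcal T(Y_b)\}_b$ for every family of objects. These structures must be compatible with pullback and disjoint union, and families of morphisms must act smoothly.

A \emph{one-parameter family} of invertible QFT's is defined in the same way, with super line bundles over $\R$ in place of super lines.
\end{defn}

The \emph{partition function} $Z$ of $\mathcal T$ is its restriction to closed manifolds.

\begin{defn}
A \emph{local functional} with values in an abelian Lie group is a function $s$ on isomorphism classes of closed $n$-manifolds with fields, which is smooth in families, vanishes on $\varnothing$, and satisfies the gluing law
\begin{equation}\label{eq_glue}
s(L_1M_1)+s(L_2M_2)=s(L_1M_2)+s(L_2M_1)
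\end{equation}
for all objects $Y$ and all $M_1,M_2\colon\varnothing\to Y$ and $L_1,L_2\colon Y\to\varnothing$.
\end{defn}

The case $Y=\varnothing$ shows that $s$ is additive under disjoint union.

\begin{prop}\label{prop_partition}
Taking partition functions is a bijection from isomorphism classes of invertible QFT's to $\C^\times$-valued local functionals. The same holds for one-parameter families.
\end{prop}

\begin{proof}
A partition function satisfies \eqref{eq_glue}, because $Z(L_jM_k)$ is the pairing of a vector in the line $\mathcal T(Y)$ with a covector. For the converse, let $U=\C^\times$, or $U=C^\infty(\R,\C^\times)$ in the case of families.

Every object is joined in both directions, by cylinders, to a product germ. To see this, deform $e$ and $f$ to product form, and interpolate between $A$ and a connection for which $\nu$ is parallel. If $K\colon Y_0\to Y_1$ is a bordism between product germs, then $\overline K$ is a bordism $Y_1\to Y_0$ by means of $\gamma$. So whenever there is a morphism $Y_0\to Y_1$, there is one in the opposite direction. Also, a cylinder with both ends outgoing gives a morphism $\varnothing\to Y\sqcup Y'$ for each $Y$. Hence inverting all morphisms produces a Picard groupoid $\mathcal P$.

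For each $Y$ in the component of $\varnothing$, choose $M_Y\colon\varnothing\to Y$ and $L_Y\colon Y\to\varnothing$, taking identities for $Y=\varnothing$. The group $\pi_1\mathcal P$ is generated by the elements
\[
M_{Y_1}^{-1}KM_{Y_0}=(L_{Y_1}M_{Y_1})^{-1}(L_{Y_1}KM_{Y_0}),\qquad K\colon Y_0\to Y_1,
\]
and so by closed manifolds. If $Z$ is a normalized $U$-valued function satisfying the gluing law, then $K\mapsto Z(L_{Y_1}KM_{Y_0})/Z(L_{Y_1}M_{Y_1})$ respects composition, and it agrees with $Z$ on closed manifolds. Thus such functions are the same as homomorphisms $\pi_1\mathcal P\to U$.

Our target Picard groupoid has $\pi_0=\Z/2$ and $\pi_1=U$, and its $k$-invariant identifies $\Z/2$ with the $2$-torsion of $U$. A pair of homomorphisms on $\pi_0$ and $\pi_1$ is induced by a symmetric monoidal functor if and only if it respects the $k$-invariants. The functors inducing it form, up to isomorphism, a torsor over $\mathrm{Ext}(\pi_0\mathcal P,U)$; see \cite[Appendix B]{HS}. This group vanishes because $U$ is divisible. So each homomorphism $\pi_1\mathcal P\to U$ comes from a functor $\mathcal T$, unique up to isomorphism.

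It remains to treat smoothness. Assume that $Z$ is smooth. For a family $K_b$ of endomorphisms of a fixed $Y$, choose $M\colon\varnothing\to Y\sqcup Y'$ and $L\colon Y\sqcup Y'\to\varnothing$. Then $\mathcal T(K_b)=Z(L(K_b\sqcup\mathrm{id})M)/Z(LM)$ is smooth. Composing with a fixed reverse morphism, we see that every family of morphisms between fixed objects acts smoothly.

Now let $Y_b$ be a family of objects. Near $b_0$ there are families of cylinders $C_b\colon Y_{b_0}\to Y_b$ and $C'_b\colon Y_b\to Y_{b_0}$, obtained by modifying a fixed cylinder near one end. The $\mathcal T(C_b)$ must be a smooth trivialization, so there is at most one smooth structure. In these trivializations, a family $K_b\colon Y_b\to\widetilde Y_b$ acts by
\[
\mathcal T(\widetilde C_b'\widetilde C_b)^{-1}\,\mathcal T(\widetilde C_b'K_bC_b),
\]
which is smooth. The case of identity morphisms shows that the trivializations are compatible with each other. They are clearly compatible with pullback, disjoint union and isomorphisms of functors.
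\end{proof}

As in \cite[Subsection 7.2]{YY}, we express reflection positivity through partition functions.

\begin{defn}
An invertible QFT is \emph{reflection positive} if $Z(\overline M)=\overline{Z(M)}$ for all closed $M$, and $Z$ is positive on all doubles. Two such theories are \emph{deformation equivalent} if they are isomorphic to members of a one-parameter family of reflection positive theories. An \emph{action} is a $\C$-valued local functional $S$ with $S(\overline M)=\overline{S(M)}$.
\end{defn}

\begin{lem}\label{lem_deform}
If $S$ is an action, then $e^S$ is the partition function of a reflection positive theory. Two reflection positive theories are deformation equivalent if and only if $Z_1=e^SZ_0$ for some action $S$.
\end{lem}

\begin{proof}
An action is real on doubles by Lemma \ref{lem_double} (1), which gives the first claim. Given a family $Z_t$, take $S=\int_0^1Z_t^{-1}\partial_tZ_t\,dt$. Given $S$, apply Proposition \ref{prop_partition} to the family $e^{tS}Z_0$.
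\end{proof}

\section{The anomaly polynomial}\label{sec_anomaly}

In this section $G_n$ may be any Lie group with a homomorphism to $\mathrm O(n)$. A path of fields $\phi_t$ on a fixed bundle $P\to M$ defines a connection with no $dt$-component and a map to $X$ on $[0,1]\times M$.

\begin{thm}\label{thm_anomaly}
Let $s$ be an $\R/\Z$-valued local functional. There are a real-valued local functional $S$ and a form $\omega\in\Omega_\clo^{n+1}(X;N_n)$ such that
\begin{equation}\label{eq_anomaly}
\int_0^1\frac{d}{dt}s(\phi_t)\,dt=S(\phi_1)-S(\phi_0)+\int_{[0,1]\times M}\cw(\omega)
\end{equation}
for every path of fields on a closed manifold $M$.
\end{thm}

This applies to any invertible QFT, by writing $Z=|Z|e^{2\pi is}$. The proof occupies the rest of the section.

\subsection{The infrared limit}

A variation of $\phi$ is a section $u=(\dot A,\dot e,\dot f)$ of the vector bundle $T^*M\otimes(\mathrm{ad}\,P\oplus V)\oplus f^*TX$. We fix a connection on $TX$, and use its exponential map to define $\phi+u$ for small $u$. For closed $M$, put
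\[
E_\phi(u)=\frac d{dt}\Big|_{t=0}s(\phi+tu).
\]
Smoothness of $s$ on the families $\phi+t_1u_1+t_2u_2$ shows that $E_\phi$ is linear. Smoothness on the families $(t,\tau)\mapsto\phi+\tau u_t$ shows that $E_\phi$ computes the derivative of $s$ along any path through $\phi$. Moreover $E_\phi(u)$ is smooth in families of $(\phi,u)$. A linear functional which is smooth along smooth curves is bounded \cite[2.11]{KM}, so $E_\phi$ is continuous on the Fr\'echet space of variations.

Suppose that $u$ is supported in the interior of a closed coordinate ball. By \eqref{eq_glue}, $E_\phi(u)$ depends only on the restriction of $(\phi,u)$ to a neighborhood of the ball. Conversely, a field given near a ball in $\R^n$ can be transplanted to a torus, smoothly in families. To do so, trivialize $P$ and compose the coefficient functions with a map which is the identity near the ball and is constant outside a larger ball. So $E_\phi(u)$ makes sense for such locally given data.

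For $\epsilon>0$, put $\phi^\epsilon=(P,A,\epsilon^{-1}e,f)$ and $u^\epsilon=(\dot A,\epsilon^{-1}\dot e,\dot f)$.

\begin{lem}\label{lem_expansion}
The function $\epsilon^nE_{\phi^\epsilon}(u^\epsilon)$ extends smoothly to $\epsilon=0$, jointly with any parameters on which $(\phi,u)$ depends. Its Taylor coefficient of $\epsilon^n$ is $\int_M\mathcal E(\phi;u)$. Here $\mathcal E(\phi;u)$ is a density, natural under open embeddings, whose value at $x$ is linear in $u(x)$ and is a smooth function of the $2n$-jet of $\phi$ at $x$.
\end{lem}

\begin{proof}
By a partition of unity, assume that $u$ is supported in a small coordinate ball, over which $P$ is trivialized and which $f$ maps into a chart of $X$. Choose a smooth function $\chi$ with compact support in the open unit ball and with integral one. For small $\epsilon$,
\[
u=\epsilon^{-n}\int\chi\big((\cdot-x)/\epsilon\big)\,u\;dx
\]
in the space of variations. The pullback of $\phi^\epsilon$ under $w\mapsto x+\epsilon w$ is
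\[
\phi_{x,\epsilon}=\big(\epsilon A_j(x+\epsilon w)\,dw^j,\ e_j(x+\epsilon w)\,dw^j,\ f(x+\epsilon w)\big),
\]
and the pullback $u_{x,\epsilon}$ of $u^\epsilon$ is given by the same formula. These form smooth families of fields and variations near the unit ball, including at $\epsilon=0$. By continuity and locality of $E$,
\[
\epsilon^nE_{\phi^\epsilon}(u^\epsilon)=\int E_{\phi_{x,\epsilon}}(\chi u_{x,\epsilon})\,dx .
\]
The integrand is smooth in $x$, $\epsilon$ and the parameters, and it has compact support in $x$. This proves the first claim.

Replace $\phi$ and $u$ by their Taylor polynomials of degree $n$ at $x$. This changes $(\phi_{x,\epsilon},u_{x,\epsilon})$ by $\epsilon^{n+1}R_\epsilon$, with $R_\epsilon$ smooth. Treating the factor $\epsilon^{n+1}$ as an independent parameter, we see that the integrand changes by $O(\epsilon^{n+1})$. Since Taylor polynomials form a finite-dimensional family, the coefficient of $\epsilon^n$ in the integrand is a universal smooth function of the $n$-jets of $\phi$ and $u$ at $x$. It is linear in the jet of $u$, and integration by parts gives $\mathcal E$.

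A density which is pointwise linear in $u$ is determined by its integrals. So $\mathcal E$ does not depend on the coordinates or on the trivialization, and it is natural.
\end{proof}

\begin{prop}\label{prop_IR}
There is a real-valued local functional $S_1$ such that the first variation of $s-S_1$ is $\int_M\mathcal E(\phi;u)$.
\end{prop}

\begin{proof}
For a smooth function $g$ on $[0,1]$ with Taylor coefficients $g_j$ at $0$, define the finite part
\[
\mathrm{f.p.}\!\int_0^1\frac{g(\epsilon)}{\epsilon^{n+1}}\,d\epsilon=\int_0^1\frac{g(\epsilon)-\sum_{j\le n}g_j\epsilon^j}{\epsilon^{n+1}}\,d\epsilon+\sum_{j<n}\frac{g_j}{j-n}.
\]
This is linear and continuous in $g$. Checking monomials and the remainder separately gives
\begin{equation}\label{eq_fp}
\mathrm{f.p.}\!\int_0^1\frac d{d\epsilon}\big(\epsilon^{-n}g(\epsilon)\big)\,d\epsilon=g(1)-g_n .
\end{equation}
We have $\frac d{d\epsilon}s(\phi^\epsilon)=-\epsilon^{-1}E_{\phi^\epsilon}((0,e,0)^\epsilon)$. So Lemma \ref{lem_expansion} allows us to define
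\[
S_1(\phi)=\mathrm{f.p.}\!\int_0^1\frac d{d\epsilon}s(\phi^\epsilon)\,d\epsilon ,
\]
and shows that it is smooth in families. It satisfies \eqref{eq_glue}, since the integrand does for each $\epsilon$. Differentiating under the finite part and using \eqref{eq_fp}, we find that its first variation is $E_\phi(u)-\int_M\mathcal E(\phi;u)$.
\end{proof}

\subsection{Descent}

For a principal $G_n$-bundle $P$ over an $n$-manifold $M$, not necessarily compact, let $\mathcal F(P)$ be the space of fields on $P$. Let $\mathfrak a(P)$ be the Lie algebra of invariant vector fields on $P$. It acts on $M\times\mathcal F(P)$. We use the local part of the Cartan model for this action; compare \cite{FP}.

\begin{defn}
An element of $C^{p,q,r}$ is a rule which assigns a $p$-form
\[
\alpha(\phi;u_1,\dots,u_q;\xi_1,\dots,\xi_r)\in\Omega^p(M;\det V)
\]
to every $P\to M$, field $\phi\in\mathcal F(P)$, variations $u_j$ of $\phi$, and $\xi_j\in\mathfrak a(P)$. It must be multilinear, alternating in the $u_j$, symmetric in the $\xi_j$, natural under open embeddings of bundles, and given in coordinates by a smooth function of jets of some fixed order. Its \emph{weight} is $q+2r$ and its \emph{degree} is $p+q+2r$.
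\end{defn}

We regard $\alpha$ as a form on $\mathcal F(P)\times M$ depending polynomially on $\xi$. The Cartan differential is
\[
d_{\mathfrak a}=d+\delta-\iota_{\mathcal F}-\iota_M .
\]
Here $d$ and $\delta$ are the exterior derivatives on $M$ and on $\mathcal F(P)$, and $\iota_{\mathcal F}+\iota_M$ is contraction with the vector field generated by $\xi$. Naturality gives $d_{\mathfrak a}^2=0$. The operator $d$ preserves $q$ and $r$, and the other three raise the weight.

The next lemma is essentially due to Wald \cite{Wa}.

\begin{lem}\label{lem_Wald}
Let $\alpha\in C^{p,q,r}$ with $q+r\ge1$. Assume either that $p<n$ and $d\alpha=0$, or that $p=n$ and $\int_M\alpha=0$ whenever all the arguments $u_j,\xi_j$ are supported in one coordinate ball. Then $\alpha=d\beta$ for some $\beta\in C^{p-1,q,r}$.
\end{lem}

\begin{proof}
We may forget the symmetry conditions, and restore them at the end by averaging. Regard $\alpha$ as a linear differential operator of order at most $k$ in its first argument $v$. This argument is a section of a vector bundle which, like $TM$, has a natural connection built from $\phi$ and the fixed connection on $TX$. For $v=\xi_1$ we use here the identification $TP/G_n\simeq V\oplus\mathrm{ad}\,P$ given by $(e,A)$.

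The symbol $\sigma(\zeta)$ of order $k$ is a $p$-form, homogeneous of degree $k$ in $\zeta\in T^*M$, and $\zeta\wedge\sigma=0$. The natural operator $\partial=\sum_j\iota_{\partial/\partial x^j}\,\partial/\partial\zeta_j$ satisfies
\[
\partial(\zeta\wedge\sigma)+\zeta\wedge\partial\sigma=(n-p+k)\sigma .
\]
If $k\geq1$, substitute symmetrized covariant derivatives of $v$ for $\zeta$ in $\partial\sigma/(n-p+k)$. This gives a natural $\beta$ such that $\alpha-d\beta$ has order at most $k-1$ in $v$ and satisfies the same hypothesis. So we may assume that $k=0$. If $p<n$, the displayed identity now gives $\alpha=0$. If $p=n$, then $\alpha$ is pointwise linear in $v$ and has zero integrals, so again $\alpha=0$.
\end{proof}

\begin{prop}\label{prop_descent}
There is a $d_{\mathfrak a}$-closed element $\Xi=\Xi_1+\dots+\Xi_{n+1}$ of degree $n+1$, where $\Xi_m$ has weight $m$ and $\Xi_1=\mathcal E\in C^{n,1,0}$.
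\end{prop}

\begin{proof}
The lowest part of $d_{\mathfrak a}\mathcal E$ has weight two. Its components are $\delta\mathcal E\in C^{n,2,0}$ and $-\iota_{\mathcal F}\mathcal E\in C^{n,0,1}$. Take arguments supported in a ball and transplant them to a torus, where $\int\mathcal E$ is the differential of $s-S_1$. Then $\int\delta\mathcal E=0$ because a differential is closed, and $\int\iota_{\mathcal F}\mathcal E=0$ because $s-S_1$ is invariant under automorphisms. Lemma \ref{lem_Wald} gives $\Xi_2$ such that $d_{\mathfrak a}(\Xi_1+\Xi_2)$ has weight at least three.

Suppose that $d_{\mathfrak a}(\Xi_1+\dots+\Xi_{m-1})$ has weight at least $m\ge3$. Its part of weight $m$ has $p=n+2-m<n$, and it is $d$-closed because $d_{\mathfrak a}^2=0$. So Lemma \ref{lem_Wald} gives $\Xi_m$. For $m=n+2$ we have $p=0$, and the lemma says that this last part vanishes.
\end{proof}

\subsection{Transgression to flat space}

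For $x\in X$, let $\phi_x$ be the flat field on $\R^n$, with trivial bundle and connection, standard coframe, and $f\equiv x$. The group $G_n$ acts on it by automorphisms fixing the origin. Pull back $\Xi$ along
\[
X\to\mathcal F(\R^n\times G_n)\times\R^n,\qquad x\mapsto(\phi_x,0),
\]
and restrict $\xi$ to $\mathfrak g_n$. The image of this map is fixed by $G_n$, so the result is a closed form
\begin{equation}\label{eq_omega}
\omega\in\Omega^{n+1}_\clo(X;N_n).
\end{equation}
We will show that this is the anomaly polynomial.

A \emph{framed family} is a submersion $T\to B$ with $n$-dimensional fibers, together with the following data on the total space: a principal $G_n$-bundle $P$ with connection $A$, a map $f\colon T\to X$, and a form $e\in\Omega^1(T;V)$ which restricts to a coframe on every fiber. A morphism of framed families is a fiberwise local diffeomorphism, over any smooth map of bases, along which all these data are pulled back.

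The kernel of $(e,A)$ is a $G_n$-invariant horizontal distribution for $P\to B$. Differentiating the fiberwise field $\phi$ along it gives a one-form $\vartheta$ on $B$ with values in variations. Its curvature is a two-form $\Theta$ on $B$ with values in $\mathfrak a$ of the fibers. For $\alpha\in C^{p,q,r}$, define
\[
\kappa(\alpha)=\alpha(\phi;\vartheta,\dots,\vartheta;\Theta,\dots,\Theta)\in\Omega^{p+q+2r}(T;\det V),
\]
where forms on the fibers are extended by zero on horizontal vectors. This is the Chern--Weil map of the Cartan model \cite[Chapter 7]{BGV}, and we use its standard signs and normalizations. It is natural under morphisms, and
\[
d\kappa(\alpha)=\kappa(d_{\mathfrak a}\alpha).
\]
The usual proof of this identity is local and applies unchanged. The exterior derivative on $T$ is the sum of the fiberwise derivative, the horizontal covariant derivative, and contraction with $\Theta$. By naturality of $\alpha$, the covariant derivative acts through its arguments. It sends $\phi$ to $\vartheta$, $\vartheta$ to the variation generated by $\Theta$, and $\Theta$ to zero.

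\begin{prop}\label{prop_transgression}
There is a form $\Lambda\in\Omega^n(T;\det V)$, natural in the framed family, such that $\kappa(\Xi)=\cw(\omega)+d\Lambda$.
\end{prop}

\begin{proof}
The coframe identifies $V$ with the vertical tangent bundle of $T\to B$. So $A$ defines geodesics in the fibers, and we get a map
\[
\Phi\colon V\times\R\to T,\qquad\Phi(v,\epsilon)=\exp(\epsilon v),
\]
on a neighborhood of the zero section $z\colon T\times\R\to V\times\R$. We make this neighborhood into a framed family over $T\times\R$. Pull back $P$, $A$ and $f$ by $\Phi$. Let $\nabla v$ be the covariant differential of the tautological section, and set
\[
e'=e\circ(d\exp)_{\epsilon v}\circ\nabla v,\qquad \widetilde e=(1-\epsilon^2)\,e'+\epsilon\,\Phi^*e .
\]
On the fibers we have $\Phi^*e=\epsilon e'$, so $\widetilde e$ restricts to $e'$ there. This is a coframe near the zero section.

Let $\widetilde\kappa(\Xi)$ be the closed form associated with this family. Then $z^*\widetilde\kappa(\Xi)$ is a closed form on $T\times\R$. We compute its restrictions to $\epsilon=1$ and $\epsilon=0$.

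At $\epsilon=1$ we have $\widetilde e=\Phi^*e$, so $\Phi$ is a morphism to the original family. Since $\Phi\circ z$ is the identity of $T$, the restriction is $\kappa(\Xi)$.

At $\epsilon=0$ the data $P,A,f$ are pulled back from $T$, and $\widetilde e=\nabla v$. Thus the fiber over $y\in T$ is the flat field $\phi_{f(y)}$, and the horizontal distribution is the one given by $A$. The form $\vartheta$ is the constant variation $df$ of the map, and $\Theta$ is the curvature of $A$, acting through $\mathfrak g_n$. The zero section is horizontal, so only the components of $\Xi$ with $p=0$ contribute. By \eqref{eq_omega}, the restriction is $\cw(\omega)$.

Now let $\Lambda$ be the integral of $z^*\widetilde\kappa(\Xi)$ over $\epsilon\in[0,1]$. It is natural, because morphisms commute with the fiberwise exponential map near the zero section.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_anomaly}]
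A closed manifold with a field is a framed family over a point, so we can put $S_2(\phi)=\int_M\Lambda$. By naturality of $\Lambda$, this is smooth in families and satisfies \eqref{eq_glue}.

A path of fields defines a framed family $[0,1]\times M\to[0,1]$ with $\vartheta=\dot\phi_t\,dt$ and $\Theta=0$. On it we have $\kappa(\Xi)=dt\wedge\mathcal E(\phi_t;\dot\phi_t)$. Propositions \ref{prop_IR} and \ref{prop_transgression} and Stokes' theorem give \eqref{eq_anomaly} with $S=S_1+S_2$.
\end{proof}

\section{The classification}\label{sec_class}

From now on $G$ is a symmetry type. We call a local functional \emph{odd} if $s(\overline M)=-s(M)$. A real-valued odd functional vanishes on doubles, by Lemma \ref{lem_double} (1).

\subsection{From the differential model to QFT's}

\begin{prop}\label{prop_realize}
For every $(\omega,h)\in\hIO$, the function $\exp(2\pi ih)$ is the partition function of a reflection positive invertible QFT.
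\end{prop}

\begin{proof}
The function $h$ is odd. It is smooth by \eqref{eq_compat} applied to paths of fields, and it vanishes on doubles by Lemma \ref{lem_double} (2). By Proposition \ref{prop_partition}, it remains to check the gluing law.

Take $M_1,M_2\colon\varnothing\to Y$ and $L\colon Y\to\varnothing$. Glue $[\frac12,1]\times M_1$ and $[-1,-\frac12]\times M_2$ to $[-1,1]\times L$ along $Y$, and round the corners near $Y$. The result $W$ is locally a product, so the fields pull back to it and $\cw(\omega)=0$. Its top face is $LM_1$ and its bottom face is $LM_2$. The rest of its boundary is a cycle made of $M_1$, $M_2$ and $[-\frac12,\frac12]\times Y$, which does not depend on $L$. By \eqref{eq_compat}, $h(LM_1)-h(LM_2)$ does not depend on $L$. This is \eqref{eq_glue}.
\end{proof}

\subsection{From cylinders to bordisms}\label{subsec_handles}

\begin{prop}\label{prop_handles}
Let $s$ be a local functional with values in $\R$ or $\R/\Z$ which vanishes on doubles, and let $\omega\in\Omega^{n+1}_\clo(X;N_G)$. If
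\[
s(M_+)-s(M_-)=\int_W\cw(\omega)
\]
holds for the cylinders defined by paths of fields, then it holds for all bordisms $W$ between closed manifolds with fields.
\end{prop}

\begin{proof}
Let $\Delta(W)$ be the difference of the two sides. It is additive under composition. By Stokes' theorem it is unchanged when the data on $W$ are deformed relative to the boundary. By hypothesis it is also unchanged under deformations which move the fields on the boundary. So it depends only on the homotopy classes of the $G$-structure and of the map, and it vanishes whenever $W$ is a cylinder. After a deformation, any regular level of a Morse function carries a field. It is therefore enough to treat a bordism $W$ with one critical point, say of index $k$.

Such a bordism has the form $([0,1]\times M^\circ)\cup H_k$; see \cite[Section 3]{Mi}. Here $M^\circ$ is the complement of the surgery region, and $H_k$ is the standard contractible trace of the surgery from $S^{k-1}\times D^{n+1-k}$ to $D^k\times S^{n-k}$. The two pieces meet along $[0,1]\times S^{k-1}\times S^{n-k}$.

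Fix a point $x$ in each component of $X$. Fix model data on $H_k$, with constant map $x$, which are pulled back from the $n$-dimensional factor near this side face. Up to homotopy, a $G$-structure on $H_k$ is unique if $\rho_n$ is onto $\mathrm O(n)$, and is otherwise determined by its orientation. A coordinate reflection of $H_k$ reverses the orientation. So, after reparametrizing the handle if necessary, we can deform the data on $W$ to agree with the model on $H_k$. We can further deform them, relative to $H_k$, to be pulled back from $M^\circ$ on $[0,1]\times M^\circ$.

Now $\int_W\cw(\omega)=\int_{H_k}\cw(\omega)$, and $s(M_+)-s(M_-)$ is independent of $M^\circ$ by \eqref{eq_glue}. Hence $\Delta(W)$ is a constant $\Delta_k$, depending only on $k$ and $x$.

Lemma \ref{lem_double} (2), applied to $D^n$ with constant map $x$, gives a disc $W$ with $\Delta(W)=0$. So $\Delta_0=0$. For $0\le k\le n$, the cylinder $[0,1]\times S^n$ has a Morse function with exactly two critical points, of indices $k$ and $k+1$. So $\Delta_k+\Delta_{k+1}=0$, and all $\Delta_k$ vanish.
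\end{proof}

\subsection{The proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm_main}]
(1) The functions $\exp(S+2\pi ih)$ are partition functions of reflection positive theories, by Lemma \ref{lem_deform} and Proposition \ref{prop_realize}.

Conversely, let $Z=|Z|e^{2\pi is}$ be the partition function of a reflection positive theory. Then $\log|Z|$ is an action, and $s$ is odd and vanishes on doubles. Theorem \ref{thm_anomaly} gives a real-valued local functional $S'$ and a form $\omega'\in\Omega^{n+1}_\clo(X;N_n)$. By Lemma \ref{lem_poly},
\[
\omega'=\omega+\beta\otimes\Pf,\qquad\omega\in\Omega^{n+1}_\clo(X;N_G),\quad\beta\in\Omega^1_\clo(X),
\]
where the second term is absent for odd $n$.

Compare \eqref{eq_anomaly} for a path and for its conjugate. The left hand side changes sign. So does the integral of $\cw(\omega)$, since $P(1)$ and its connection are unchanged while $\psi$ is reflected. The integral of $\cw(\beta\otimes\Pf)$ is unchanged, since the Euler form depends only on the connection induced on $TM$. Taking half the difference, we find that \eqref{eq_anomaly} holds for $\omega$ and the odd functional
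\[
S^-(M)=\tfrac12\big(S'(M)-S'(\overline M)\big).
\]
Thus Proposition \ref{prop_handles} applies to $h=s-S^-$ and $\omega$, and gives \eqref{eq_compat} for all bordisms between manifolds with fields.

For an arbitrary cycle $M$, choose a bordism $W\colon M'\to M$ from a manifold with a field, and put $h(M)=h(M')+\int_W\cw(\omega)$. By Fact \ref{fact_YY} (2), this is independent of the choice and satisfies \eqref{eq_compat}. So $(\omega,h)\in\hIO$, and $Z=\exp(S+2\pi ih)$ for the action $S=\log|Z|+2\pi iS^-$.

For uniqueness, suppose that $\exp(S+2\pi ih)=1$. Then $S=-2\pi is$, where $s$ is a real-valued odd local functional lifting $h$. For a path of fields, the number $s(\phi_t)-s(\phi_0)-\int_{[0,t]\times M}\cw(\omega)$ is an integer which depends continuously on $t$, so it is zero. Proposition \ref{prop_handles}, now with real values, gives $s(M_+)-s(M_-)=\int_W\cw(\omega)$ for all $W$.

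Taking $W$ closed, we conclude from Fact \ref{fact_YY} (1) that $\omega=d\alpha_0$. Then $s-\cw(\alpha_0)$ is a homomorphism $\Omega_n^G(X)\to\R$, so it equals $\cw(\alpha_1)$ for a closed form $\alpha_1$. With $\alpha=\alpha_0+\alpha_1$ we have $S=-2\pi i\,\cw(\alpha)$. The pairs $(\omega,h)$ and $a(\alpha)$ have the same form and agree on manifolds with fields, so they are equal. Conversely, every pair $(-2\pi i\,\cw(\alpha),a(\alpha))$ clearly gives $Z=1$.

(2) By (1), Proposition \ref{prop_partition} and Fact \ref{fact_YY} (3), the map $\QFT\to\IO$ is well defined, natural and surjective, with kernel $\exp(\Act)$. Again by (1), $e^S=1$ if and only if $S=2\pi i\,\cw(\alpha)$ with $a(\alpha)=0$. This means that $\alpha$ is closed and $\cw(\alpha)$ is integer-valued. By Fact \ref{fact_YY} (1), these functions $\cw(\alpha)$ are exactly the homomorphisms $\Omega_n^G(X)\to\Z$.

(3) This follows from (2) and Lemma \ref{lem_deform}.
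\end{proof}

\begin{rem}
The proof used the positivity of $Z$ only on one double of a disc, with a constant map, for each component of $X$. Given $Z(\overline M)=\overline{Z(M)}$, positivity on these spheres therefore implies positivity on all doubles.
\end{rem}

\subsection{Levi-Civita connections and complex metrics}\label{subsec_variants}

Following \cite{YY}, call a field \emph{physical} if $A$ induces the Levi-Civita connection of the metric defined by $e$. All the definitions of Section \ref{sec_QFT} can be repeated with physical fields only.

\begin{prop}\label{prop_physical}
Theorem \ref{thm_main} holds for theories and actions defined on physical fields.
\end{prop}

\begin{proof}
Adding a unique $\so(V)$-valued one-form to $A$ turns any field $\phi$ into a physical field $\phi^{\mathrm{LC}}$. This operation is local, smooth in families, and compatible with conjugates and doubles. Applying it to the cylinders used in Proposition \ref{prop_partition} proves that proposition, and hence Lemma \ref{lem_deform}, for physical fields.

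Given $Z$ on physical fields, apply Theorem \ref{thm_main} (1) to $\phi\mapsto Z(\phi^{\mathrm{LC}})$ and restrict. This gives the existence of $S$ and $(\omega,h)$.

Suppose that $\exp(S+2\pi ih)=1$ on physical fields. Let $I(\phi)$ be the integral of $\cw(\omega)$ along the linear path from $\phi^{\mathrm{LC}}$ to $\phi$. It is a real-valued odd local functional, and $h(\phi)=h(\phi^{\mathrm{LC}})+I(\phi)$. So $\widetilde S(\phi)=S(\phi^{\mathrm{LC}})-2\pi iI(\phi)$ is an action extending $S$, with $\exp(\widetilde S+2\pi ih)=1$ on all fields. This gives the uniqueness statement. Parts (2) and (3) follow as before.
\end{proof}

A complex quadratic form on a real vector space is \emph{allowable} if in some real coordinates it is $\sum\lambda_jy_j^2$, with $\lambda_j\ne0$ and $\sum|\arg\lambda_j|<\pi$. The allowable forms make up a contractible open set \cite[Theorem 2.2 and Proposition 2.4]{KS}. So the space $\mathrm{Met}_\C(M)$ of allowable metrics on a closed manifold is a connected, simply connected open subset of a Fr\'echet space.

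Let $\phi$ be a physical field on $M$, and write $g\in\mathrm{Met}_\C(M)$ as $\langle\widehat g e,e\rangle$ with $\widehat g$ a symmetric endomorphism of $V\otimes\C$. Each eigenvalue of $\widehat g$ is a positive multiple of some $g(\bar v,v)=\sum\lambda_j|y_j(v)|^2$, so it is not in $(-\infty,0]$. Hence the principal square root $\widehat g^{1/2}$ is holomorphic in $g$. So is the unique $\so(V)\otimes\C$-valued one-form $c_g$ for which $A+c_g$ is torsion-free with respect to $\widehat g^{1/2}e$. For Riemannian $g$, we obtain a physical field $\phi[g]=(P,A+c_g,\widehat g^{1/2}e,f)$ with metric $g$.

Call a theory on physical fields \emph{holomorphic} if each function $g\mapsto Z(\phi[g])$ extends to a nowhere vanishing holomorphic function on $\mathrm{Met}_\C(M)$. In a deformation of holomorphic theories, we require the extensions to be smooth in the parameter. This is the holomorphy axiom of \cite{KS}, imposed on partition functions. We keep smooth germs along boundaries, where \cite{KS} use real-analytic ones.

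\begin{prop}
The deformation classes of holomorphic reflection positive invertible QFT's are also in bijection with $\IO$.
\end{prop}

\begin{proof}
For $(\omega,h)\in\hIO$ we have
\[
h(\phi[g])=h(\phi)+\int_{[0,1]\times M}\cw(\omega),
\]
where the cylinder carries the connection $A+\tau c_g$. The integral makes sense for allowable $g$ and is holomorphic. So every class is represented by a holomorphic theory.

If $Z_0$ and $Z_1$ are holomorphic and have the same class, then $Z_1=e^SZ_0$ by Proposition \ref{prop_physical}. The extension of $Z_1/Z_0$ has a holomorphic logarithm on $\mathrm{Met}_\C(M)$. Since the Riemannian metrics form a connected set, it can be chosen to extend $S(\phi[g])$. Then $e^{tS}Z_0$ is a deformation of holomorphic theories. Conversely, the class is invariant under all deformations.
\end{proof}

\subsection{Examples}

\begin{ex}
Take $n=3$ and let $X$ be a point. For $G=\mathrm{SO}$ we have $\Omega_3^G=0$, and $\Omega_4^G\simeq\Z$ by the signature. So every reflection positive invertible theory deforms to a gravitational Chern--Simons theory with anomaly polynomial $mp_1/3$, for a unique integer $m$. For $G=\mathrm{Spin}^c$ we have $\Omega_3^G=0$ and $\Omega_4^G\simeq\Z^2$. So two integers, corresponding to the electric and thermal Hall conductances, form a complete invariant.
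\end{ex}

\begin{ex}\label{ex_singular}
Take $n=1$, $G=\mathrm{SO}$ and $X=\R$. For a nonzero real function $\chi\in C_c^\infty(0,\infty)$, put
\[
S(M)=\sum_{y\in f^{-1}(0)}\chi(|df|_y).
\]
Only transverse zeros contribute, so $S$ is smooth in families, and it is an action. Its first variation is a distribution supported on $f^{-1}(0)$, and is nonzero in general. Thus $e^S$ is a reflection positive invertible QFT whose variation is not given by a smooth density. In particular, the actions in Theorem \ref{thm_main} (1) cannot be restricted to integrals of smooth Lagrangians.
\end{ex}

\end{document}
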